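\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\calD}{\mathcal D}
\newcommand{\calP}{\mathcal P}
\newcommand{\calR}{\mathcal R}
\newcommand{\sfM}{\mathsf M}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The ionic Vlasov--Poisson system in high dimensions]{Global classical solutions to the ionic Vlasov--Poisson system in dimensions four, five and six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ionic Vlasov--Poisson system on $\R^d$, $4\le d\le 6$, has global classical solutions for compactly supported data of arbitrary size, with no symmetry assumption. The electrons are either confined by a profile with a polynomial lower bound, or neutralized by a uniform background. In the latter case all solutions scatter. The proof combines a pointwise screening estimate for the Poisson--Boltzmann equation with a bilinear space-time estimate between slow and fast ions.
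\end{abstract}

\maketitle

\section{Introduction}

We consider the ionic Vlasov--Poisson system in the whole space:
\begin{equation}\label{IVP}
\begin{cases}
\p_t f+v\cdot\nabla_x f+E\cdot\nabla_v f=0&\text{in }(0,\infty)\times\R^d\times\R^d,\\
\rho=\int_{\R^d}f\dd v,\quad E=-\nabla_x\Phi&\text{in }(0,\infty)\times\R^d,\\
-\Delta_x\Phi=\rho+b-g\,e^{\Phi}&\text{in }(0,\infty)\times\R^d,
\end{cases}
\end{equation}
with $\Phi\to0$ as $|x|\to\infty$. The unknown $f\ge0$ is the distribution of the ions, $ge^\Phi$ is the density of the thermalized electrons, and $b$ is a fixed positive background charge. We refer to \cite{BGNS} for the origin of the Boltzmann law. Two settings are treated.
\begin{itemize}
\item[(C)] \textbf{Confined electrons.} Here $b=0$, $g\in C^1\cap L^1(\R^d)$, and there is $K\ge1$ such that $|\nabla g|\le Kg$ and $g(x)\ge K^{-1}(1+|x|)^{-K}$. An example is $g=(1+|x|^2)^{-d}$.
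\item[(U)] \textbf{Uniform background.} Here $b=g=1$.
\end{itemize}

The model with confined electrons goes back to F. Bouchut \cite{Bo}, who constructed weak solutions in $\R^3$. M. Griffin-Pickering and M. Iacobelli proved global well-posedness in $\R^3$ \cite{GI2} and on the torus of dimension two or three \cite{GI1}, and bounded domains were treated by L. Cesbron and M. Iacobelli \cite{CI}. In arbitrary dimension, Y.-P. Choi, D. Koo and S. Song \cite{CKS} obtained global Lagrangian solutions on the torus. Their result leaves open whether smooth solutions stay smooth when $d\ge4$. For the linearized version $(1-\Delta)\Phi=\rho$ of (U), scattering near vacuum is studied in \cite{IRW}.

For the Vlasov--Poisson system without electrons, global regularity in $\R^3$ is classical \cite{LP,Pf,Sc}. Recently, Z. Wang \cite{Wa} derived a space-time bound on the density from D. Serre's compensated integrability \cite{Se1,Se2}. E. Katriadakis \cite{Ka} applied this tool to subsets of particles and improved their tail bounds iteratively, which settled the repulsive case in $\R^4$. In dimensions $d\ge5$ his theorem covers forces $|x|^{-\alpha}$ with $\alpha<3$, whereas the Coulomb exponent is $d-1$. To our knowledge, no global regularity result for general large data is available for a Coulomb interaction when $d\ge5$.

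A heuristic computation explains the obstruction. Since $f$ and the energy are bounded, ions of speed $P\gg1$ can reach the density $P^d$ on a ball of radius $L=P^{-1-2/d}$, for a time $L/P$. Their Coulomb field $P^dL$ changes velocities by less than $P$ only if $d<2+2\sqrt2\approx4.8$. An argument that treats the electrons as a perturbation thus stops at $d=4$. However, the electrons should screen the charge beyond the Debye length $P^{-d/2}$ and reduce the field to about $P^{d/2}$. The condition then becomes $d<3+\sqrt{13}\approx6.6$.

Our first result makes the screening precise. Let $\av{\rho}_r(x)$ be the average of $\rho$ over $B_r(x)$, and set
\[
\calD\rho(x):=\sum_{r\in\{1,\frac12,\frac14,\dots\}}\min\Big\{\frac1r,\ r\av{\rho}_r(x)\Big\}.
\]
The second entry of the minimum is the Coulomb field produced at scale $r$. The first one ensures that each term is at most $\av\rho_r^{1/2}$.

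\begin{theorem}[Screening estimate]\label{thm:pb}
Let $d\ge3$ and $0\le\rho\in C_c^1(\R^d)$. Then $\eqref{IVP}_3$ has a unique solution $\Phi\in C^2(\R^d)$ vanishing at infinity. The following bounds hold at every point, with $C$ independent of $\rho$.
\begin{enumerate}[(i)]
\item \textbf{Confined electrons.} In the case \textup{(C)},
\[
|\nabla\Phi|\le C(1+\calD\rho)\log(2+|x|+\calD\rho).
\]
\item \textbf{Uniform background.} In the case \textup{(U)},
\[
|\nabla\Phi|\le C\,\calD\rho\,\log(2+\calD\rho)+C\min\{1,\ e^{-|\cdot|/2}*\rho\}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
On the torus, it was shown in \cite{CKS} that the exponential term gives $\Phi\in H^1\cap L^q$ for all $q<\infty$ as soon as $\rho\in L^p$ with $p>1$. Theorem \ref{thm:pb} is a pointwise form of this damping effect. Its proof uses a Keller--Osserman barrier \cite{Ke,Os} and Kato's inequality \cite{Kato}.
\end{remark}

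We turn to the Cauchy problem. A \emph{classical solution} of \eqref{IVP} is a nonnegative $C^1$ solution whose support is compact on compact time intervals. The main result reads as follows.

\begin{theorem}[Global regularity and scattering]\label{thm:main}
Let $d\in\{4,5,6\}$, assume \textup{(C)} or \textup{(U)}, and let $0\le f_0\in C_c^1(\R^d\times\R^d)$. Then \eqref{IVP} has a unique global classical solution with $f(0)=f_0$. In the case \textup{(U)}, it also has the following properties.
\begin{enumerate}[(i)]
\item \textbf{Bounded velocities and decay.} There is $C>0$ such that, for all $t\ge0$, we have $|v|+|x-tv|\le C$ on the support of $f(t)$ and
\[
\|\rho(t)\|_{L^\infty}+\|E(t)\|_{L^\infty}\le C(1+t)^{-d}.
\]
\item \textbf{Scattering.} There is a compactly supported Lipschitz function $f_\infty$ such that
\[
\sup_{x,v}|f(t,x+tv,v)-f_\infty(x,v)|\le C(1+t)^{2-d}.
\]
\end{enumerate}
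\end{theorem}

The heuristic above compares ions of similar speed. The main difficulty is that a dense group of slow ions may accelerate a small group of much faster ones. We control this by a bilinear estimate between the two groups, and by the fact that fast ions quickly leave the region occupied by slow ones. The outcome is a bound on the velocities that is polynomial in the logarithmic factor of Theorem \ref{thm:pb}, which closes the argument.

\begin{remark}[Scope]
The theorem reaches the largest dimension allowed by the heuristic, but we make no claim for $d\ge7$. The proof uses the dispersion of the whole space and does not apply to the torus. It also does not cover exponentially decaying profiles $g$.
\end{remark}

Section \ref{sec:pb} contains the proof of Theorem \ref{thm:pb}. In Section \ref{sec:ap} we bound the support for a class of Vlasov equations, and in Section \ref{sec:gl} we deduce Theorem \ref{thm:main}. The facts we need on compensated integrability are recalled in Appendix \ref{app}.

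\section{Screening in the Poisson--Boltzmann Equation}\label{sec:pb}

\subsection{Preliminaries}
Let $G$ and $Y$ be the decaying fundamental solutions of $-\Delta$ and $1-\Delta$. Recall that $0<Y\le G$, and that $Y(y)\le Ce^{-|y|/2}$ for $|y|\ge\frac12$. We use two standard consequences of the Green representation (see \cite{GT}):
\begin{gather}
|\nabla u(0)|\le \frac Cr\av{|u|}_r(0)+C\int_{B_r}\frac{|\Delta u(y)|}{|y|^{d-1}}\dd y,\label{grad}\\
\|\nabla^2u\|_{\infty}\le C\log(2+\|\nabla\Delta u\|_\infty)\qquad\text{if }\|u\|_\infty+\|\Delta u\|_\infty\le1.\label{hess}
\end{gather}

We first put (C) and (U) in a common form. In the case (U), set $U=0$. In the case (C), $g$ is bounded and integrable, and we let $U$ be the solution of $\Delta U=ge^U$ lying between the subsolution $-G*g$ and the supersolution $0$. It vanishes at infinity, and it is bounded in $C^{2,\alpha}$ by interior estimates. With $n:=ge^U$ and $\phi:=\Phi-U$, equation $\eqref{IVP}_3$ becomes
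\begin{equation}\label{pb}
-\Delta\phi+w=\rho,\qquad w:=n(e^\phi-1),\qquad \phi\to0\ \text{ as }|x|\to\infty.
\end{equation}
After enlarging $K$, we have
\begin{equation}\label{n}
0<n\le K,\qquad|\nabla n|\le Kn,\qquad|\log n(x)|\le K\log(2+|x|).
\end{equation}
The potential energy is
\[
\calP[\rho]:=\int_{\R^d}\frac12|\nabla\phi|^2+n(\phi e^\phi-e^\phi+1)\dd x\ge0.
\]
The next lemma collects basic facts. Periodic counterparts of the comparison argument and of the $L^q$ bound in (iii) are in \cite{CKS}.

\begin{lemma}\label{lem:basic}
For $0\le\rho\in C^1_c(\R^d)$, equation \eqref{pb} has a unique solution $\phi\in C^2$, and $0\le\phi\le G*\rho$. Let $\phi_1,\phi_2$ correspond to two such densities $\rho_1,\rho_2$.
\begin{enumerate}[(i)]
\item If $\|\rho_i\|_{L^1\cap L^\infty}\le M$, then
\begin{gather*}
\|\phi_i\|_{W^{1,\infty}}\le C_M,\qquad\|\nabla^2\phi_i\|_\infty\le C_M\log(2+\|\nabla\rho_i\|_\infty),\\
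\|\phi_1-\phi_2\|_{W^{1,\infty}}\le C_M\|\rho_1-\rho_2\|_{L^1\cap L^\infty}.
\end{gather*}
\item We have $\int\phi_1(\rho_2-\rho_1)\le\calP[\rho_2]-\calP[\rho_1]\le\int\phi_2(\rho_2-\rho_1)$.
\item In the case \textup{(U)}, $\phi\le Y*\rho$ and $\|e^\phi-1\|_q\le\|\rho\|_q$ for $1<q\le\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $0$ and $G*\rho$ are a subsolution and a supersolution, which gives existence. Kato's inequality yields $-\Delta|\phi_1-\phi_2|\le|\rho_1-\rho_2|$, so that $|\phi_1-\phi_2|\le G*|\rho_1-\rho_2|$. This gives uniqueness and, with \eqref{grad}--\eqref{hess}, assertion (i).

In the case (U) we have $(1-\Delta)\phi\le\rho$, hence $\phi\le Y*\rho$. Let $\beta$ be nondecreasing, locally Lipschitz and zero near $0$, with $0\le\beta(s)\le(e^s-1)^{q-1}$. Testing \eqref{pb} with $\beta(\phi)$ gives
\[
\int w\beta(\phi)\le\int\rho\beta(\phi)\le\|\rho\|_q\Big(\int w\beta(\phi)\Big)^{1-1/q}.
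\]
Letting $\beta(s)$ increase to $(e^s-1)^{q-1}$, and then $q\to\infty$, proves (iii).

In both settings $w\in L^1\cap L^\infty$. Thus $\phi=G*(\rho-w)$, $\nabla\phi\in L^2$, and the equation for $\phi_i$ may be tested with $\phi_j$. The functional
\[
J_i(\psi):=\int\rho_i\psi-\tfrac12|\nabla\psi|^2-n(e^\psi-1-\psi)\dd x
\]
is concave, so $J_i(\phi_j)\le J_i(\phi_i)=\calP[\rho_i]$. This is (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:pb}}
We estimate $\nabla\phi$ at a given point, which we translate to the origin. All balls and averages are centered there, and all radii are dyadic. Let $D:=\calD\rho(0)$, and let $r\le1$ be the largest radius with $r^{-1}>D$. For $s\le r$, the term of $\calD\rho(0)$ with index $s$ is smaller than $s^{-1}$, so it equals $s\av\rho_s$. Hence
\begin{equation}\label{r}
\sum_{s\le r}s\av\rho_s\le D<\frac1r\le1+2D.
\end{equation}

\medskip
\noindent\textbf{(Step I: Upper bound for the potential)} Let $\psi:=G*(\rho1_{B_r})\ge0$ and $u:=\phi-\psi$. By \eqref{n},
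\[
\Delta u=w\ge e^{-K}n(0)e^u-K\qquad\text{in }B_r.
\]
Consider the barrier
\[
\bar u(y):=\log\frac{C_0r^2}{n(0)(r^2-|y|^2)^2},\qquad\text{for which}\quad\Delta\bar u\le\frac{(4d+8)r^2}{(r^2-|y|^2)^2}.
\]
Since $r^2(r^2-|y|^2)^{-2}\ge1$, we have $\Delta\bar u\le e^{-K}n(0)e^{\bar u}-K$ for a large $C_0=C_0(d,K)$. As $\bar u=+\infty$ on $\p B_r$, the maximum principle gives $u\le\bar u$.

For $s\le r/4$, let $\psi_s:=G*(\rho1_{B_{4s}})$. On $B_{2s}$, \eqref{r} implies
\[
\psi-\psi_s\le C\sum_{s'\le r}s'^2\av\rho_{s'}\le CrD\le C.
\]
Therefore, with a large $C_1=C_1(d,K)$,
\begin{equation}\label{kappa}
\phi\le\psi_s+\kappa\quad\text{in }B_{2s},\qquad\kappa:=\log\frac{C_1}{n(0)r^2}>0.
\end{equation}

\medskip
\noindent\textbf{(Step II: Averages of the electron density)} By Kato's inequality, $\Delta(\phi-\kappa)_+\ge1_{\{\phi>\kappa\}}(w-\rho)$. We test this with a cutoff supported in $B_{2s}$ and equal to one on $B_s$. Using \eqref{kappa}, we find
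\[
\int_{B_s\cap\{\phi>\kappa\}}w\le\int_{B_{2s}}\rho+\frac C{s^2}\int_{B_{2s}}\psi_s\le C\int_{B_{4s}}\rho.
\]
On $B_s\cap\{\phi\le\kappa\}$ we have $w\le Cn(0)(e^\kappa-1)$. Thus
\[
\av w_s\le C\av\rho_{4s}+Cn(0)(e^\kappa-1)\qquad\text{for all }s\le r/4.
\]

\medskip
\noindent\textbf{(Step III: Conclusion)} From \eqref{r} and \eqref{kappa} we also get $\av\phi_{r/4}\le CrD+\kappa$. Applying \eqref{grad} on $B_{r/4}$ and summing over dyadic shells, we obtain
\begin{equation}\label{final}
|\nabla\phi(0)|\le C\Big(D+\frac\kappa r+r\,n(0)(e^\kappa-1)\Big).
\end{equation}
The last term is at most $C/r$, so
\[
|\nabla\phi(0)|\le C(1+D)\big(\log(2+D)+|\log n(0)|\big).
\]
By \eqref{n}, this proves (i). It also proves (ii) when $D\ge1$.

It remains to treat (U) with $D<1$, so that $r=1$. Let $m$ be the value of $e^{-|\cdot|/2}*\rho$ at the origin. By Lemma \ref{lem:basic}(iii), $\phi\le\psi+Cm$ in $B_{1/2}$. Hence the inequality in \eqref{kappa} holds with $\kappa=C\min\{1,D+m\}$. Steps II and III used only this inequality, so \eqref{final} holds with the new $\kappa$. This gives (ii). \qed

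\section{A Priori Bound on the Support}\label{sec:ap}

Throughout this section, $d\in\{4,5,6\}$ and $0<T<1$. Let $f\ge0$ be a compactly supported $C^1$ solution of
\[
\p_tf+v\cdot\nabla_xf+F\cdot\nabla_vf=0\qquad\text{on }[0,T]\times\R^d\times\R^d,
\]
where $F(t,x)$ is continuous and locally Lipschitz in $x$. We write $\rho=\int f\dd v$ and
\[
z:=(x-tv,v),\qquad Q:=2+\sup\{|z|:f(t,x,v)>0,\ 0\le t\le T\}.
\]
For $r>0$ and a density $\sigma(t,x)\ge0$, define
\[
\Theta_r[\sigma]:=\min\Big\{\av\sigma_{(1-t)r}^{3/d},\ (1-t)r\,\av\sigma_{(1-t)r}\Big\}.
\]
The factor $1-t$ comes from a change of variables in Section \ref{sec:gl}, which maps $[0,\infty)$ to $[0,1)$.

\begin{proposition}\label{prop:ap}
Let $A\ge1$ and $\Lambda\ge2$. Assume that
\begin{enumerate}[(a)]
\item $f\le A$ and $\iint(1+|z|^2)f\dd x\dd v\le A$ on $[0,T]$, and $|z|\le A$ on the support of $f(0)$;
\item $\log Q\le\Lambda$, and there is a set $\calR\subset(0,\Lambda]$ with at most $\Lambda$ elements such that
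\[
|F|\le\Lambda\Big(1+\sum_{r\in\calR}\Theta_r[\rho]\Big)\qquad\text{wherever }\rho>0.
\]
\end{enumerate}
Then $Q\le C\Lambda^N$, where $C=C(d,A)$ and $N=N(d)$.
\end{proposition}

In the rest of this section, $X\lesssim X'$ means $X\le CX'$, and $X\lessapprox X'$ means $X\le C\Lambda^NX'$. The constants have the dependence above and may change from line to line. Double integrals are over $(t,x)\in(0,T)\times\R^d$ unless indicated otherwise, and $p:=1+3/d$.

\subsection{Dyadic decomposition}
The letters $P,R$ denote dyadic numbers. Set
\[
\rho_R:=\int f\,1_{\{R\le|z|<2R\}}\dd v,\qquad\nu_R:=\frac1R\iint|F|\rho_R,\qquad\mu_R:=\nu_{R/2}+\nu_R+\nu_{2R}.
\]
Note that $\rho_R\lesssim R^d$. Fix a smooth $0\le\chi\le1$ that is supported in $(\frac12,4)$ and equal to one on $[1,2]$, and let $f_R:=\chi(|z|/R)f$. Since $z$ is invariant under free transport,
\begin{equation}\label{fR}
\p_tf_R+v\cdot\nabla_xf_R+\operatorname{div}_v(Ff_R)=S_R,\qquad|S_R|\lesssim R^{-1}|F|f\,1_{\{R/2\le|z|<4R\}}.
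\end{equation}
Let $R_0$ be the smallest dyadic number with $R_0\ge4A+\Lambda$. For $R\ge R_0$ we have $f_R(0)=0$. Therefore
\begin{equation}\label{mass}
\sup_{t\le T}\|f_R(t)\|_{L^1_{x,v}}+\|S_R\|_{L^1_{t,x,v}}+R^{-1}\|Ff_R\|_{L^1_{t,x,v}}\lesssim\mu_R.
\end{equation}

\subsection{Space-time estimates}
The first bound below is an Eulerian version of estimates in \cite{Ka,Wa}. The second applies compensated integrability to a sum of two tensors, in the spirit of \cite{Se3}. The third is a local gain of moments of the type found in \cite{GJP,LP2}.

\begin{lemma}\label{lem:st}
Let $P,R\ge R_0$ and $r\in\calR$. Then
\begin{gather}
\iint\rho_R^p\lesssim R\mu_R^{1+1/d},\qquad\iint\rho_R^p\lesssim R^{-1-2/d}(1+R^2\mu_R),\label{lin}\\
\iint\rho_R^{1/d}\av{\rho_P}_{(1-t)r}^{1+2/d}\lesssim\min\{1,P/R\}^{1/d}\,P\mu_P\,\mu_R^{1/d},\label{bil}\\
\int_0^T\!\!\int_{|x|\le10P}\rho_R\dd x\dd t\lesssim\frac PR\,\mu_R\qquad\text{if }P\le R.\label{loc}
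\end{gather}
\end{lemma}

\begin{proof}
\textbf{(Step I: Linear estimates)} Let $\sfM_R:=\int(1,v)\otimes(1,v)f_R\dd v$, extended by zero outside $0\le t\le T$. Its rows are indexed by $0,\dots,d$. By \eqref{fR}, the divergence of $\sfM_R$ in $(t,x)$ is
\[
\int(1,v)S_R\dd v+\Big(0,\ F\int f_R\dd v\Big),
\]
plus the traces of $\int(1,v)f_R\dd v$ at the two ends of the time interval. Since $|v|\le4R$ on the support of $f_R$, \eqref{mass} bounds the total masses:
\begin{equation}\label{div}
\|(\operatorname{Div}\sfM_R)_0\|\lesssim\mu_R,\qquad\|(\operatorname{Div}\sfM_R)_i\|\lesssim R\mu_R\quad(1\le i\le d).
\end{equation}
Lemma \ref{lem:det} gives $\det\sfM_R\gtrsim\rho_R^{d+3}$. The first bound in \eqref{lin} now follows from Theorem \ref{thm:serre}.

For the second, divide $[0,T]$ into at most $1+2R^2\mu_R$ intervals, on each of which the integral of $R^{-1}|F|(\rho_{R/2}+\rho_R+\rho_{2R})$ is at most $R^{-2}$. By (a), $\|f_R(t)\|_{L^1}\lesssim R^{-2}$. Thus \eqref{div} holds on each interval with $R^{-2}$ in place of $\mu_R$, and each interval contributes at most $CR^{-1-2/d}$.

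\medskip
\noindent\textbf{(Step II: Bilinear estimate)} By \eqref{mass}, we may assume $\mu_P,\mu_R>0$. For $|h|\le r\le P$, consider the Galilean translate
\[
f_P^h(t,x,v):=f_P(t,x+(1-t)h,v-h).
\]
It solves \eqref{fR} with translated force and source, and it is supported in $\{|x|\le10P,\ |v|\le5P\}$. Its tensor $\sfM_P^h$ therefore satisfies \eqref{div} with $P$ in place of $R$. Set
\[
\sfM:=\sfM_P^h+\varepsilon\sfM_R,\qquad\varepsilon:=\min\{1,P/R\}\,\frac{\mu_P}{\mu_R}.
\]
Since $\varepsilon\mu_R\le\mu_P$ and $\varepsilon R\mu_R\le P\mu_P$, Theorem \ref{thm:serre} gives
\begin{equation}\label{sum}
\iint(\det\sfM)^{1/d}\lesssim P\mu_P^{1+1/d}.
\end{equation}

Fix $(t,x)$ with $\sigma:=\int f_P^h\dd v>0$. Then $\det\sfM_P^h\gtrsim\sigma^{d+3}$ and $\sfM_P^h\le C\sigma\operatorname{diag}(1,P^2,\dots,P^2)$. Moreover $|x|\le10P$, so on the support of $f_R(t,x,\cdot)$ we have
\begin{equation}\label{fast}
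R/2\le|z|\le|x|+2|v|\lesssim P+|v|.
\end{equation}
For a positive definite matrix $X$ and a positive semidefinite matrix $X'$, one has $\det(X+X')\ge\det X\cdot\operatorname{tr}(X^{-1}X')$. Consequently,
\[
\det\sfM\gtrsim\varepsilon\sigma^{d+2}\int\Big(1+\frac{|v|^2}{P^2}\Big)f_R\dd v\gtrsim\max\{1,R/P\}\,\frac{\mu_P}{\mu_R}\,\sigma^{d+2}\rho_R.
\]
We insert this in \eqref{sum} and use $\sigma\ge\rho_P(t,x+(1-t)h)$. Averaging over $h\in B_r$ and applying Jensen's inequality yields \eqref{bil}.

\medskip
\noindent\textbf{(Step III: Exit of the fast particles)} Let $\omega:=v\cdot x\,(P^2+|x|^2)^{-1/2}$. Then
\[
|\omega|\le|v|,\qquad|\nabla_v\omega|\le1,\qquad v\cdot\nabla_x\omega\ge\frac{P^2|v|^2}{(P^2+|x|^2)^{3/2}}.
\]
Multiplying \eqref{fR} by $\omega$ and using \eqref{mass}, we get
\[
\int_0^T\!\!\int_{|x|\le10P}\int|v|^2f_R\dd v\dd x\dd t\lesssim PR\mu_R.
\]
By \eqref{fast} and \eqref{mass}, the left-hand side of \eqref{loc} is at most $CR^{-2}(PR+P^2)\mu_R$.
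\end{proof}

\subsection{Proof of Proposition \ref{prop:ap}}
For $k\ge1$, consider the statement
\begin{equation}\tag{$\mathrm H_k$}
\nu_R\lessapprox R^{-k}\qquad\text{for all }R\ge1.
\end{equation}
We prove $(\mathrm H_1)$, raise $k$ to $24$ in finitely many steps, and then conclude.

\medskip
\noindent\textbf{(Step I: Proof of $(\mathrm H_1)$)} Let $Z:=\|\rho\|_{L^p_{t,x}}$, which is finite. Averaging does not increase $L^p$ norms, so (b) and H\"older's inequality give
\begin{equation}\label{budget}
\iint|F|\rho\lessapprox1+Z^p.
\end{equation}
In particular $R\mu_R\lessapprox1+Z^p$. The second bound in \eqref{lin} then yields
\[
\|\rho_R\|_{L^p_{t,x}}\lessapprox R^{-2/(d+3)}(1+Z)\qquad(R\ge R_0).
\]
For a dyadic $R_1\ge R_0$, the particles with $|z|<R_1$ have density at most $CR_1^d$ and mass at most $A$. Summing over the remaining shells, we find
\[
Z\le CR_1^3+C\Lambda^NR_1^{-2/(d+3)}(1+Z).
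\]
We choose $R_1\lessapprox1$ so large that the coefficient of $1+Z$ is at most $\frac12$. Then $Z\lessapprox1$, and \eqref{budget} gives $(\mathrm H_1)$.

\medskip
\noindent\textbf{(Step II: Decomposition of the force)} Assume $(\mathrm H_k)$ for some $k\ge1$. For $c>0$, the function $s\mapsto\min\{s^{3/d},cs\}$ is concave and vanishes at zero, so $\Theta_r$ is subadditive. Writing $\Theta_{P,r}:=\Theta_r[\rho_P]$ and using $R_0\lessapprox1$, we obtain
\begin{equation}\label{dec}
|F|\lessapprox1+\sum_{R_0\le P\le Q}\ \sum_{r\in\calR}\Theta_{P,r}\qquad\text{wherever }\rho>0.
\end{equation}
There are at most $2\Lambda^2$ terms. Each $\Theta_{P,r}$ vanishes for $|x|>10P$, and $\Theta_{P,r}\lesssim P^3$.

We need a second uniform bound. With $\ell=(1-t)r$,
\[
\Theta_{P,r}\lesssim\ell\min\{P^d,\ \ell^{-d/p}\|\rho_P(t)\|_p\}\le P^{d-p}\|\rho_P(t)\|_p^{p/d}.
\]
The first bound in \eqref{lin} and $(\mathrm H_k)$ therefore give
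\begin{equation}\label{LdLinf}
\|\Theta_{P,r}\|_{L^d_tL^\infty_x}\lessapprox P^{e_k/d},\qquad e_k:=d^2-d-2-k\Big(1+\frac1d\Big).
\end{equation}

Now fix $R\ge R_0$ and let $I_{P,r}:=R^{-1}\iint\Theta_{P,r}\rho_R$. By \eqref{dec} and \eqref{mass},
\begin{equation}\label{nu}
\nu_R\lessapprox R^{-1}\mu_R+\max_{P,r}I_{P,r}.
\end{equation}
We distinguish $P\le R^a$ from $P>R^a$, where
\[
a:=\begin{cases}0.499&\text{if }1\le k\le10,\\0.51&\text{if }10<k\le12,\\0.56&\text{if }k>12.\end{cases}
\]

\medskip
\noindent\textbf{(Step III: Slow sources)} We claim that, with $\eta:=0.004$,
\begin{equation}\label{slow}
I_{P,r}\lessapprox R^{-\eta}\mu_R\qquad\text{if }P\le R^a.
\end{equation}
If $k\le10$, then \eqref{loc} and $\Theta_{P,r}\lesssim P^3$ give
\[
I_{P,r}\lesssim P^4R^{-2}\mu_R\le R^{4a-2}\mu_R=R^{-\eta}\mu_R.
\]
Let $k>10$. By \eqref{mass} and \eqref{loc}, the function $t\mapsto\int_{|x|\le10P}\rho_R\dd x$ has norm at most $C(P/R)^{1-1/d}\mu_R$ in $L^{d/(d-1)}(0,T)$. Hence \eqref{LdLinf} implies
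\[
I_{P,r}\lessapprox\big(P^{e_k+d-1}R^{-(2d-1)}\big)^{1/d}\mu_R.
\]
For $d=6$, the number $a(e_k+d-1)=a(33-7k/6)$ is at most $10.88$ if $10<k\le12$, and at most $10.64$ if $k>12$, while $2d-1=11$. For $d=4,5$, it is at most $5.6$, while $2d-1\ge7$. This proves \eqref{slow}.

\medskip
\noindent\textbf{(Step IV: The remaining sources)} Let $P>R^a$. By H\"older's inequality,
\[
\iint\av{\rho_P}_{(1-t)r}^{3/d}\,\rho_R\le\Big(\iint\rho_R^{1/d}\av{\rho_P}_{(1-t)r}^{1+2/d}\Big)^{\frac3{d+2}}\Big(\iint\rho_R^p\Big)^{\frac{d-1}{d+2}}.
\]
Set $\beta:=\frac{d^2+2}{d(d+2)}<1$ and $\gamma:=\frac{3d}{2(d-1)}$, so that $\gamma(1-\beta)=\frac3{d+2}$. Using \eqref{lin}, \eqref{bil} and $(\mathrm H_k)$, we obtain
\[
I_{P,r}\lessapprox B^{1-\beta}\mu_R^\beta,\qquad B:=\Big(\min\{1,P/R\}^{1/d}\,\frac{P^{1-k}}R\Big)^\gamma.
\]
We claim that $B\le R^{-k'}$, where $k':=k+\frac1{50}$. Since $d\le6$, we have $\gamma\ge1.8$ and $\gamma(1+1/d)\ge2.1$. If $P\ge R$, then $B\le R^{-1.8k}\le R^{-k'}$. If $P=R^\alpha$ with $a\le\alpha\le1$, then
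\[
B\le R^{-\lambda(\alpha)},\qquad\lambda(\alpha):=2.1(1-\alpha)+1.8\alpha k.
\]
The function $\lambda$ is affine, and $\lambda(1)\ge k'$. In the three ranges of $k$, the difference $\lambda(a)-k$ is, respectively,
\[
1.0521-0.1018k\ge0.034,\qquad1.029-0.082k\ge0.045,\qquad0.924+0.008k\ge1.
\]
This proves the claim.

\medskip
\noindent\textbf{(Step V: Iteration and conclusion)} Combining \eqref{nu} with Steps III and IV, we arrive at
\[
\nu_R\lessapprox R^{-\eta}\mu_R+R^{-k'(1-\beta)}\mu_R^\beta\qquad(R\ge R_0).
\]
The quantity $\mathcal N:=\sup_{R\ge1}R^{k'}\nu_R$ is finite, because $\nu_R=0$ for $R>Q$. We use the last display for $R\ge R_1\ge R_0$, and $(\mathrm H_k)$ for $R<R_1$. This gives
\[
\mathcal N\le C\Lambda^N\big(R_1+R_1^{-\eta}\mathcal N+\mathcal N^\beta\big).
\]
Choose $R_1\lessapprox1$ with $C\Lambda^NR_1^{-\eta}\le\frac12$. Since $\beta<1$, we get $\mathcal N\lessapprox1$, which is $(\mathrm H_{k'})$.

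After a fixed number of iterations we reach $(\mathrm H_{24})$. Since $e_{24}\le0$, \eqref{dec} and \eqref{LdLinf} show that $\int_0^T|F|\dd t\lessapprox1$ along every characteristic on which $f>0$. Along it, $\dot z=(-tF,F)$ and $|z(0)|\le A$. Hence $Q\lessapprox1$. \qed

\section{Construction of Global Solutions}\label{sec:gl}

We now prove Theorem \ref{thm:main}. We assume $f_0\not\equiv0$, the other case being trivial. Constants may depend on $f_0$ and $g$.

\subsection{Local theory and conservation of energy}
The standard iteration for the Vlasov--Poisson system (see \cite[Theorem 1.1]{Re}) applies to \eqref{IVP}, with the three bounds of Lemma \ref{lem:basic}(i) in place of the Coulomb estimates. Let $f^{j+1}$ be the transport of $f_0$ by the field of $f^j$.

The first bound controls the supports of the iterates on an interval that depends only on $\|f_0\|_{L^1\cap L^\infty}$ and on the initial velocity support. The second bound and Gr\"onwall's lemma control their $C^1$ norms on the same interval. The third gives uniform convergence, as well as uniqueness. The potentials are bounded in $C^{2,\alpha}$, so their second derivatives converge, and the limit $f$ is of class $C^1$.

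We thus have a unique maximal classical solution on $[0,T_*)$. If $T_*<\infty$, then its velocity support is unbounded on $[0,T_*)$.

The norms $\|f(t)\|_{L^1}$ and $\|f(t)\|_{L^\infty}$ are constant. Lemma \ref{lem:basic}(i)--(ii) and the continuity equation give
\[
\frac{\mathrm d}{\mathrm dt}\calP[\rho]=\int\phi\,\p_t\rho\dd x=\iint v\cdot\nabla\phi\,f\dd x\dd v.
\]
Consequently, the energy
\[
\mathcal E:=\iint\Big(\frac12|v|^2+U\Big)f\dd x\dd v+\calP[\rho]
\]
is conserved. Since $U$ is bounded and $\calP\ge0$, the kinetic energy is bounded on $[0,T_*)$. In particular, $\iint|x-tv|^2f\dd x\dd v$ is bounded on bounded time intervals.

\subsection{Proof of global existence}

\begin{lemma}\label{lem:supp}
Let $0<T_0\le T_*$, with $T_0<\infty$ in the case \textup{(C)}. If $\iint|x-tv|^2f\dd x\dd v$ is bounded on $[0,T_0)$, then $|x-tv|+|v|$ is bounded on the support of $f(t)$, uniformly for $t<T_0$.
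\end{lemma}

\begin{proof}
Fix $T_1<T_0$. All constants below are independent of $T_1$. We use a pseudo-conformal change of variables (compare \cite{FOPW}):
\[
\tau=\frac t{1+t},\qquad y=\frac x{1+t},\qquad u=(1+t)v-x,\qquad\tilde f(\tau,y,u)=f(t,x,v).
\]
It preserves phase-space volume, and $\tilde f$ solves the Vlasov equation with force $F=(1+t)^3E$ and density $\tilde\rho=(1+t)^d\rho$. Moreover,
\[
(y-\tau u,u)=(x-tv,\ v-(x-tv)),\qquad\av{\tilde\rho}_{(1-\tau)r}(y)=(1+t)^d\av\rho_r(x).
\]
Thus $\tilde f$ satisfies assumption (a) of Proposition \ref{prop:ap} on $[0,T_1/(1+T_1)]$, with $A$ independent of $T_1$. Let $Q$ be the corresponding size of its support. Then
\begin{equation}\label{rhoinf}
\|\rho(t)\|_\infty\le CQ^d(1+t)^{-d},\qquad\log(2+\calD\rho)\le C\log Q.
\end{equation}

We check (b). For $r\le1$ and $s\ge0$, we have $\min\{r^{-1},rs\}\le\min\{s^{1/2},s\}\le s^{3/d}$. Also $(1+t)^{3-d}\le1-\tau$, because $d\ge4$. Hence
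\[
(1+t)^3\min\{r^{-1},r\av\rho_r\}\le\Theta_r[\tilde\rho]\qquad(r\le1).
\]
By \eqref{rhoinf}, the radii $r<Q^{-d}$ contribute at most $C(1+t)^{-d}$ to $\calD\rho$. If $\calR_0$ denotes the set of dyadic radii in $[Q^{-d},1]$, it follows that
\begin{equation}\label{DF}
(1+t)^3\calD\rho\le C+\sum_{r\in\calR_0}\Theta_r[\tilde\rho].
\end{equation}

In the case (C), $t$ is bounded and $|x|\le CQ$ on the support. Theorem \ref{thm:pb}(i) and \eqref{DF} then give (b) with $\calR=\calR_0$ and $\Lambda=C\log Q$.

In the case (U), let $L:=4d\log Q\ge1$. By \eqref{rhoinf},
\[
e^{-|\cdot|/2}*\rho\le CL^d\av\rho_L+Ce^{-L/4}\|\rho\|_\infty\le CL^d\av\rho_L+C(1+t)^{-d}.
\]
Furthermore, $(1+t)^3\min\{1,\av\rho_L\}\le\Theta_L[\tilde\rho]$. Theorem \ref{thm:pb}(ii) and \eqref{DF} give (b) with $\calR=\calR_0\cup\{L\}$ and $\Lambda=C(\log Q)^d$.

In both cases, Proposition \ref{prop:ap} yields $Q\le C(\log Q)^{dN}$. Therefore $Q$ is bounded independently of $T_1$.
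\end{proof}

If $T_*$ were finite, Lemma \ref{lem:supp} with $T_0=T_*$ would bound the velocity support on $[0,T_*)$, contradicting the continuation criterion. Hence $T_*=\infty$.

\begin{remark}
For the repulsive Vlasov--Poisson system $-\Delta\Phi=\rho$, we have $r^2\av\rho_r\le C\|\Phi\|_\infty$, and so $|E|\le C+C(1+\|\Phi\|_\infty)\calD\rho$. The same proof shows that, in dimensions five and six, a classical solution of that system can be continued as long as its potential stays bounded.
\end{remark}

\subsection{The pseudo-conformal moment}
From now on we assume (U), so that $\Phi=\phi$. To apply Lemma \ref{lem:supp} with $T_0=\infty$, we adapt the pseudo-conformal identity of \cite{IR,Pe}.

\begin{lemma}\label{lem:pc}
We have $\sup_{t\ge0}\iint|x-tv|^2f\dd x\dd v<\infty$.
\end{lemma}

\begin{proof}
\textbf{(Step I: Virial identity)} The potential and its gradient decay exponentially. Multiplying \eqref{pb} by $x\cdot\nabla\phi$ gives
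\[
W:=\int\rho\,x\cdot E\dd x=\int\frac{d-2}2|\nabla\phi|^2+d(e^\phi-1-\phi)\dd x\ge\|\nabla\phi\|_2^2.
\]
Let $I:=\iint|x|^2f$, so that $I'=2\iint x\cdot vf$ and $I''=2\iint|v|^2f+2W$. By the Cauchy--Schwarz inequality, $(\sqrt I)'$ is bounded and $(\sqrt I)''\ge W/\sqrt I$. Since $\sqrt I\le C(1+t)$, we deduce
\begin{equation}\label{mor}
\int_1^\infty\|\nabla\phi(t)\|_2^2\,\frac{\mathrm dt}t<\infty.
\end{equation}
For $t\ge1$, let $H:=\frac12\iint|v-x/t|^2f+\calP[\rho]$. Then $t^2H=\frac12I-\frac t2I'+t^2\mathcal E$, and therefore
\begin{equation}\label{H}
(t^2H)'=t(2\calP-W)\le2t\calP.
\end{equation}

\medskip
\noindent\textbf{(Step II: The potential energy is of higher order)} Let $q_0:=1+2/d$ and $2^*:=2d/(d-2)$. Since $f$ is bounded, the usual kinetic interpolation gives $\int\rho^{q_0}\le CH$. By Lemma \ref{lem:basic}(iii),
\[
\int\phi^q\le C_q\int(e^\phi-1)^{q_0}\le C_qH\qquad\text{for every }q\ge q_0.
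\]
The conjugate exponent $q_0'=(d+2)/2$ exceeds $q_0$. We may thus write $q_0'=(1-\theta)q+\theta2^*$ with $q\ge q_0$ and a small $\theta>0$. Set $\vartheta:=\theta/q_0'$. Testing \eqref{pb} with $\phi$, and then using the H\"older and Sobolev inequalities, we obtain
\[
\calP\le\int\rho\phi\le\|\rho\|_{q_0}\|\phi\|_{q_0'}\le CH^{1-\vartheta}\|\nabla\phi\|_2^{2^*\vartheta}.
\]
Now $\|\nabla\phi\|_2^2\le2\min\{\mathcal E,H\}$. Hence, for some $\delta>0$,
\begin{equation}\label{P}
2\calP\le H+C\|\nabla\phi\|_2^2\qquad\text{and}\qquad2\calP\le C_2H^{1+\delta}.
\end{equation}

\medskip
\noindent\textbf{(Step III: Decay of $H$)} By \eqref{H} and the first bound in \eqref{P}, $tH'\le-H+C\|\nabla\phi\|_2^2$. In view of \eqref{mor}, $\int_1^\infty H\dd t/t<\infty$, so there is $t_0$ with $C_2H(t_0)^\delta<1$. The second bound in \eqref{P} then shows that $tH'\le-H$ for all $t\ge t_0$. Thus $H\le C/t$. Returning to \eqref{H}, we get $(t^2H)'\le Ct^{-1-\delta}\,t^2H$, and $t^2H$ is bounded.
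\end{proof}

\subsection{Decay and scattering}
By Lemmas \ref{lem:supp} and \ref{lem:pc}, $|x-tv|+|v|$ is bounded on the support of $f$ for all times. Hence $\|\rho(t)\|_\infty\le C(1+t)^{-d}$. Lemma \ref{lem:basic}(iii) gives the same bound for $\phi$ and $\Delta\phi$, and \eqref{grad} gives it for $E$. This proves Theorem \ref{thm:main}(i).

The profile $h(t,x,v):=f(t,x+tv,v)$ is supported in a fixed compact set and solves
\begin{equation}\label{h}
\p_th+E(t,x+tv)\cdot(\nabla_v-t\nabla_x)h=0.
\end{equation}
Let $\Gamma(t):=2+\|\nabla_{x,v}h(t)\|_\infty$. From $\rho=\int h(t,x-tv,v)\dd v$ and \eqref{pb}, we get $\|\nabla\Delta\phi\|_\infty\le C(1+t)^{-d}\Gamma$. Applying \eqref{hess} to a small constant multiple of $(1+t)^d\phi$, we find
\[
\|\nabla E(t)\|_\infty\le C(1+t)^{-d}\log\Gamma(t).
\]
Differentiating the characteristics of \eqref{h} then gives
\[
\log\Gamma(t)\le\log\Gamma(0)+C\int_0^t(1+s)^{2-d}\log\Gamma(s)\dd s.
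\]
Since $d\ge4$, Gr\"onwall's lemma shows that $\Gamma$ is bounded. By \eqref{h}, $|\p_th|\le C(1+t)^{1-d}$. Integrating in time proves (ii) and completes the proof of Theorem \ref{thm:main}. \qed

\appendix
\section{Review of Compensated Integrability}\label{app}

We use Serre's inequality \cite{Se1,Se2} in the product form of \cite[Theorem 2.1]{Se3}. Here $\|\cdot\|$ denotes the total variation of a measure.

\begin{theorem}[Serre]\label{thm:serre}
Let $\sfM$ be a bounded, compactly supported field of symmetric positive semidefinite $(d+1)\times(d+1)$ matrices on $\R^{1+d}$. If its row-wise divergence is a finite measure, then
\[
\int_{\R^{1+d}}(\det\sfM)^{1/d}\le C_d\prod_{i=0}^d\|(\operatorname{Div}\sfM)_i\|^{1/d}.
\]
\end{theorem}

The next bound appears in \cite{Wa} for $d=3$ and in \cite{Ka} for general $d$. We recall its short proof.

\begin{lemma}\label{lem:det}
Let $0\le\varphi\le A$ be compactly supported in $\R^d$, and let $\sigma:=\int\varphi\dd v$. Then
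\[
\det\int(1,v)\otimes(1,v)\,\varphi\dd v\ge c_dA^{-2}\sigma^{d+3}.
\]
\end{lemma}

\begin{proof}
Assume $\sigma>0$. Let $\bar v$ and $\Sigma$ be the mean and the covariance matrix of $\varphi/\sigma$. The determinant equals $\sigma^{d+1}\det\Sigma$. By Markov's inequality, the ellipsoid $\{(v-\bar v)\cdot\Sigma^{-1}(v-\bar v)\le2d\}$ carries at least half of the mass. Therefore $\sigma\le C_dA\sqrt{\det\Sigma}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGNS} C. Bardos, F. Golse, T. T. Nguyen, R. Sentis, The Maxwell--Boltzmann approximation for ion kinetic modeling, \emph{Phys. D} 376--377 (2018).
\bibitem{Bo} F. Bouchut, Global weak solution of the Vlasov--Poisson system for small electrons mass, \emph{Comm. Partial Differential Equations} 16 (1991).
\bibitem{CI} L. Cesbron, M. Iacobelli, Global well-posedness of Vlasov--Poisson-type systems in bounded domains, \emph{Anal. PDE} 16 (2023).
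\bibitem{CKS} Y.-P. Choi, D. Koo, S. Song, Global existence of Lagrangian solutions to the ionic Vlasov--Poisson system, arXiv preprint (2025).
\bibitem{FOPW} P. Flynn, Z. Ouyang, B. Pausader, K. Widmayer, Scattering map for the Vlasov--Poisson system, \emph{Peking Math. J.} 6 (2023).
\bibitem{GJP} I. Gasser, P.-E. Jabin, B. Perthame, Regularity and propagation of moments in some nonlinear Vlasov systems, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 130 (2000).
\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.
\bibitem{GI2} M. Griffin-Pickering, M. Iacobelli, Global strong solutions in $\R^3$ for ionic Vlasov--Poisson systems, \emph{Kinet. Relat. Models} 14 (2021).
\bibitem{GI1} M. Griffin-Pickering, M. Iacobelli, Global well-posedness for the Vlasov--Poisson system with massless electrons in the 3-dimensional torus, \emph{Comm. Partial Differential Equations} 46 (2021).
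\bibitem{IRW} M. Iacobelli, S. Rossi, K. Widmayer, On the stability of vacuum in the screened Vlasov--Poisson equation, arXiv:2410.17978.
\bibitem{IR} R. Illner, G. Rein, Time decay of the solutions of the Vlasov--Poisson system in the plasma physical case, \emph{Math. Methods Appl. Sci.} 19 (1996).
\bibitem{Kato} T. Kato, Schr\"odinger operators with singular potentials, \emph{Israel J. Math.} 13 (1972).
\bibitem{Ka} E. Katriadakis, Global well-posedness for the four-dimensional repulsive Vlasov--Poisson system and for Vlasov--Riesz equations, arXiv:2609.09512.
\bibitem{Ke} J. B. Keller, On solutions of $\Delta u=f(u)$, \emph{Comm. Pure Appl. Math.} 10 (1957).
\bibitem{LP} P.-L. Lions, B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system, \emph{Invent. Math.} 105 (1991).
\bibitem{LP2} P.-L. Lions, B. Perthame, Lemmes de moments, de moyenne et de dispersion, \emph{C. R. Acad. Sci. Paris S\'er. I} 314 (1992).
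\bibitem{Os} R. Osserman, On the inequality $\Delta u\ge f(u)$, \emph{Pacific J. Math.} 7 (1957).
\bibitem{Pe} B. Perthame, Time decay, propagation of low moments and dispersive effects for kinetic equations, \emph{Comm. Partial Differential Equations} 21 (1996).
\bibitem{Pf} K. Pfaffelmoser, Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data, \emph{J. Differential Equations} 95 (1992).
\bibitem{Re} G. Rein, Collisionless kinetic equations from astrophysics: the Vlasov--Poisson system, in \emph{Handbook of Differential Equations: Evolutionary Equations}, Vol. III, Elsevier, 2007.
\bibitem{Sc} J. Schaeffer, Global existence of smooth solutions to the Vlasov--Poisson system in three dimensions, \emph{Comm. Partial Differential Equations} 16 (1991).
\bibitem{Se1} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, \emph{Ann. Inst. H. Poincar\'e C} 35 (2018).
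\bibitem{Se2} D. Serre, Compensated integrability. Applications to the Vlasov--Poisson equation and other models of mathematical physics, \emph{J. Math. Pures Appl.} 127 (2019).
\bibitem{Se3} D. Serre, Mixed determinants, Compensated Integrability and new a priori estimates in gas dynamics, arXiv:2302.06234.
\bibitem{Wa} Z. Wang, A critical density estimate for the Vlasov--Poisson system: energy conservation and moment propagation, arXiv:2607.26840.
\end{thebibliography}

\end{document}
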